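\documentclass[12pt,reqno]{amsart}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tj}{\tilde\jmath}
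\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\title[Moving spectral fronts and generic Leray solutions]{Moving Spectral Fronts and Generic Leray Solutions for the Three-Dimensional Navier--Stokes--Maxwell System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the incompressible Navier--Stokes--Maxwell system on $\T^3$ with Ohm's law and ordinary viscosity. For every initial state of finite energy, we prove that a global Leray solution exists for a residual set of electromagnetic sources in $L^1_tL^2_x$. The data need not be small or symmetric, and the sources may be confined to arbitrarily high frequencies. If the initial magnetic field lies in $H^1$, the same holds for applied electric currents alone. Existence for the zero source is left open.

The main estimate concerns a Fourier cutoff that grows double exponentially in time. We show that the Ohmic current leaking through it is controlled by the viscous and Joule dissipation, with a constant that tends to zero as the cutoff is made faster. A stability estimate for the field, uniform over Galerkin velocities, and a category argument for causal selections then remove the Lorentz defect without any uniqueness for the fluid.
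\end{abstract}

\subjclass[2020]{Primary 35Q35; Secondary 35Q61, 35D30, 76W05, 54E52}
\keywords{Navier--Stokes--Maxwell system, Leray solutions, generic solvability, spectral compactness, endpoint Strichartz estimate, causal selection}
\maketitle

\section{Introduction and main results}\label{sec:intro}

In the Navier--Stokes--Maxwell system, a viscous fluid drives an electromagnetic field through Ohm's law and is driven in turn by the Lorentz force $j\times B$. The energy identity gives the velocity one spatial derivative, but it bounds the two factors of the force only in $L^2$, and both may oscillate. Leray's compactness argument \cite{Leray} therefore breaks down. In three dimensions, global existence in the energy class is open even for smooth data.

The problem is recorded in \cite{GIM,AG} and again in \cite{HIS,SH}. We refer to \cite{ASR} for the derivation of the model and to \cite[Section~2]{AIM} for the failure of compensated compactness. In the plane, Masmoudi \cite{Masmoudi} obtained large global solutions for fields in $H^s$, $s>0$; see also \cite{MZ}. A one-dimensional compressible model is solved at the energy level in \cite{Yu1D}. In $\R^3$, global solutions are known for small data \cite{IK,GIM,HIS} and for a class of axisymmetric data when the speed of light is large \cite{AHH}. The closest result to ours is that of Ars\'enio and Gallagher \cite{AG}. They allow any velocity of finite energy, but the field must be small in $\dot H^s$, $1/2\le s<3/2$, by an amount depending on the energy.

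Our starting point is Yu's study \cite{Yu} of the Maxwell--Ohm equations with a prescribed velocity. He obtains strong compactness of the fields, and hence convergence of the Lorentz forces, by following Fourier supports: the Maxwell group does not move frequencies, and a velocity mode of frequency $K$ moves them by at most $K$. In three dimensions his criterion applies to velocities bounded in $L^2_tH^s_x$ with $s>3/2$, and he shows that compactness fails at $s=3/2$. We use the same principle in the coupled system, where only $s=1$ is available. The outcome is a global Leray solution for every datum of finite energy and a generic source.

We work on $\T^3=(\R/2\pi\Z)^3$ with the system
\begin{equation}\label{eq:NSM}
\begin{aligned}
 \partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p&=j\times B,
 &\qquad \diver u&=0,\\
 \partial_tE-\curl B&=-j+g_E,
 & j&=\sigma(E+u\times B),\\
 \partial_tB+\curl E&=g_B,
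 & \diver B&=0.
\end{aligned}
\end{equation}
The viscosity $\nu$ and the conductivity $\sigma$ are arbitrary positive constants, and the speed of light has been scaled to one. The source $g=(g_E,g_B)$ consists of an applied electric current $-g_E$ and an applied magnetic current $-g_B$. Put
\[
 \cH=\{(E,B)\in L^2(\T^3;\R^6):\diver B=0\},
 \qquad
 \cH_E=\{(E,B)\in\cH:B=0\}.
\]
We write $X=(E,B)$, and $Y=(Y_E,Y_B)$ for any other element of $\cH$. The operator $\cA X=(\curl B,-\curl E)$ generates a unitary group $S(t)$ on $\cH$, which acts unitarily on each Fourier coefficient. Throughout, we fix a divergence-free $u_0\in L^2(\T^3;\R^3)$ and a state $X_0=(E_0,B_0)\in\cH$.

Fourier series are written as $f=\sum_k\widehat f(k)e^{ik\cdot x}$. The projection onto $|k|\le N$ is $P_N$, and $Q_N=\mathrm{Id}-P_N$. We set $[k]=\max\{|k|,3\}$. The norm of $L^p(\T^3)$ is $\norm{\cdot}_p$, the $L^2$ scalar product is $\ip\cdot\cdot$, and $L^pL^q$ means $L^p_tL^q_x$.

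\begin{definition}[Leray solutions]\label{def:leray}
Let $g\in L^1(0,\infty;\cH)$. A pair $(u,X)$ is a \emph{global Leray solution} of \eqref{eq:NSM} if the following hold. The velocity is divergence-free, bounded and weakly continuous in $L^2$, with $u(0)=u_0$. Both $\nabla u$ and $j=\sigma(E+u\times B)$ belong to $L^2((0,\infty)\times\T^3)$. The momentum equation holds against smooth divergence-free test fields. The field $X\in C([0,\infty);\cH)$ satisfies
\begin{equation}\label{eq:duhamel}
 X(t)=S(t)X_0+\int_0^tS(t-s)\bigl(g-(j,0)\bigr)(s)\dd s.
\end{equation}
Finally, with $\mathcal E=\frac12(\norm u_2^2+\norm X_2^2)$,
\begin{equation}\label{eq:energy}
 \mathcal E(t)+\int_s^t\bigl(\nu\norm{\nabla u}_2^2+\sigma^{-1}\norm j_2^2\bigr)
 \le\mathcal E(s)+\int_s^t\ip gX
\end{equation}
for $s=0$ and almost every $s>0$, and for all $t\ge s$.
\end{definition}

A subset of a Banach space is \emph{residual} if it contains a dense $G_\delta$ set.

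\begin{theorem}[Generic global existence]\label{thm:main}
Assume one of the following:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $\cV=\cH$, with no further condition on the data;
\item $\cV=\cH_E$ and $B_0\in H^1(\T^3)$.
\end{enumerate}
Then the set of sources $g$ for which \eqref{eq:NSM} has a global Leray solution with initial state $(u_0,X_0)$ is residual in $L^1(0,\infty;\cV)$. For every $L>0$, the same is true with $Q_L\cV$ in place of $\cV$.
\end{theorem}

The estimate behind this theorem involves the \emph{spectral front}
\begin{equation}\label{eq:front}
 N(t)=N_0^{\exp(\Lambda t)},
 \qquad\text{which solves}\qquad
 N'=\Lambda N\log N.
\end{equation}

\begin{theorem}[Leakage across a moving front]\label{thm:front}
Let $N_0\ge3$ and $\Lambda\ge1$. Let $h\in L^2(0,\infty;\cH)$, and let $u\in L^2_{\rm loc}([0,\infty);H^1)$ be a vector field with $\nabla u\in L^2L^2$. Put
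\[
 Y(t)=\int_0^tS(t-s)P_{N(s)}h(s)\dd s.
\]
Then, with an absolute constant $C$,
\begin{equation}\label{eq:leak}
 \int_0^\infty\norm{Q_{N(t)}(u\times Y_B)(t)}_2\dd t
 \le\frac C{\sqrt\Lambda}\,\norm{\nabla u}_{L^2L^2}\norm h_{L^2L^2}.
\end{equation}
\end{theorem}

By Theorem~\ref{thm:main}, every state of finite energy generates a global Leray solution under a source which vanishes on the modes $|k|\le L$ and has arbitrarily small norm in $L^1(0,\infty;\cH)$. This is the norm that controls the work of the source in \eqref{eq:energy}. The theorem does not say whether a source given in advance is good. In particular, \emph{we do not prove existence for $g=0$}. We make no claim of uniqueness.

The cutoff has to move for the following reason. If the field is truncated at a fixed frequency $N$, the error in Amp\`ere's law is $Q_Nj$, which the energy identity bounds but does not make small. If the cutoff advances with speed $V$, a velocity mode of frequency $K$ can push across it only those waves that lie within distance $K$ of it. These waves are of age about $K/V$, so the $L^2_t$ bound on the current makes them of size $(K/V)^{1/2}$. Dispersion bounds their product with the velocity at the cost of a factor $K^{-1}(KN\log N)^{1/2}$. The resulting factor $(N\log N/V)^{1/2}$ is small when $V=\Lambda N\log N$ and $\Lambda$ is large. At this speed the front still takes infinite time to reach infinity. A second logarithm would destroy that property, so the sum over $K$ must be taken without loss. The dispersive bound combines the localization to frequency cubes of Klainerman and Tataru \cite{KT} with the logarithmic endpoint estimate used by Joly, M\'etivier and Rauch \cite{JMR}. We include a short proof.

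A small error cannot simply be discarded, since rough velocities can amplify vanishing fields to order one \cite[Theorem~1.2]{Yu}. We cancel it by a small change of the source. To show that this leaves almost no defect, we prove that the field is Lipschitz stable near any $H^1$ solution of the Maxwell--Ohm equations, uniformly over Galerkin velocities. Here the momentum equation is essential. We treat convection as in the $L^1_tL^\infty_x$ estimate of Foias, Guillop\'e and Temam \cite{FGT}, a version of which also underlies \cite{AG}. The high frequencies of the velocity are handled by the sign of the Joule term.

Generic solvability with respect to the force goes back, for the Navier--Stokes equations, to Fursikov \cite{Fursikov} and to Sohr and von Wahl \cite{SvW}. Their solutions are strong and unique. Ours may be neither, so density of the good sources does not by itself give a residual set. We obtain one by adapting the method of minimal upper semicontinuous compact-valued maps \cite[Section~7]{Phelps} to causal selections. Such selections, and the use of Zorn's lemma to find them, are familiar in differential games \cite{CP}. We know of no earlier global existence theorem in the Leray class for \eqref{eq:NSM} that covers all three-dimensional data of finite energy.

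Section~\ref{sec:front} proves Theorem~\ref{thm:front}. Section~\ref{sec:stability} introduces the Galerkin system and proves the stability estimate. These two sections are independent. Section~\ref{sec:generic} combines them to prove Theorem~\ref{thm:main}.

\section{Leakage across a moving spectral front}\label{sec:front}

In this section constants are absolute and functions may be complex-valued. For $R\ge3$, let $W_R$ be the Fourier multiplier with symbol $([k]/R)^{1/4}$.

\subsection{An endpoint estimate on frequency cubes}

\begin{lemma}[Localized endpoint estimate]\label{lem:strichartz}
Let $K\ge1$ and $R\ge3$. Suppose that the spectrum of $X\in\cH$ lies in the ball $|k|\le R$ and in an axis-parallel cube of side $K$. Then, for every interval $I$ of length at most one,
\begin{equation}\label{eq:strichartz}
 \norm{(S(t)X)_B}_{L^2(I;L^\infty)}\le C(KR\log R)^{1/2}\norm{W_RX}_2.
\end{equation}
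\end{lemma}

\begin{proof}
We first prove the bound with $\norm X_2$ on the right. If $K>2R$, replace the cube by $[-R,R]^3$. We may thus assume that $K\le2R$ and that the center $\xi_0$ of the cube satisfies $|\xi_0|\le CR$. Fix a real $\chi_0\in C_c^\infty(\R^3)$ equal to one on $[-1,1]^3$, and put $\chi(k)=\chi_0((k-\xi_0)/K)$. Since $\diver B=0$,
\[
 (S(t)X)_B=\cos(t|D|)B-\sin(t|D|)|D|^{-1}\curl E.
\]
It is therefore enough to bound the operator
\[
 \mathcal T(f_1,f_2)=\chi(D)\bigl(\cos(t|D|)f_1+\sin(t|D|)f_2\bigr)
\]
from $L^2\times L^2$ to $L^2(I;L^\infty)$. Let $\psi$ be the kernel of $\chi(D)^2$. Then $\mathcal T\mathcal T^*$ is space-time convolution with $\cos(t|D|)\psi$, and Young's inequality gives
\[
 \norm{\mathcal T}^2\le\int_{-1}^1\norm{\cos(t|D|)\psi}_\infty\dd t.
\]
By Poisson summation, $\psi$ is the periodization of $K^3e^{i\xi_0\cdot x}\psi_0(Kx)$ for a fixed Schwartz function $\psi_0$. Hence
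\[
 |\psi(x)|+R^{-1}|\nabla\psi(x)|\le CK^3\bigl(1+K\dist(x,2\pi\Z^3)\bigr)^{-4}.
\]
A sphere meets a ball of radius $r$ in area at most $Cr^2$. The mean of the right-hand side over any sphere of radius $|t|\le1$ is therefore at most $C\min\{K^3,Kt^{-2}\}$. Kirchhoff's formula
\[
 \cos(t|D|)\psi(x)=\frac1{4\pi}\int_{S^2}\bigl(\psi+t\omega\cdot\nabla\psi\bigr)(x+t\omega)\dd\omega
\]
now yields
\[
 \norm{\mathcal T}^2\le C\int_0^1(1+Rt)\min\{K^3,Kt^{-2}\}\dd t\le CKR\log R.
\]

To insert the weight, split $X$ into pieces $X_M$ with spectrum in $M/2<[k]\le M$, where $M=4,8,\dots$ and $M<2R$. By the bound just proved, the contribution of $X_M$ is at most
\[
 C(KM\log M)^{1/2}\norm{X_M}_2\le C(KR\log R)^{1/2}(M/R)^{1/4}\norm{W_RX}_2.
\]
Summing over $M$ gives \eqref{eq:strichartz}.
\end{proof}

\subsection{Summation along the front}

\begin{proof}[Proof of Theorem~\ref{thm:front}]
Formula \eqref{eq:front} defines an increasing bijection $N:\R\to(1,\infty)$. Extend $u$, $h$ and $Y$ by zero to negative times, and put $t_k=N^{-1}([k])$. Then $\widehat Y(t,k)=0$ for $t\le t_k$, and
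\[
 |\widehat Y(t,k)|\le\int_{t_k}^t|\widehat h(s,k)|\dd s\qquad(t>t_k).
\]
By Hardy's inequality, the function
\[
 H(t,k)=|\widehat h(t,k)|+\frac{|\widehat Y(t,k)|}{t-t_k},\qquad t>t_k,
\]
satisfies
\begin{equation}\label{eq:hardy}
 \sum_k\int_{t_k}^\infty H(t,k)^2\dd t\le C\norm h_{L^2L^2}^2.
\end{equation}

\emph{Step 1: a Whitney decomposition.}
Consider the pairs $\pi=(J,J')$ of half-open dyadic intervals in $[0,\infty)$, of a common length $d\in2^{\Z}$, such that $J'$ lies to the left of $J$, the two are not adjacent, and their parents are adjacent. The squares $J\times J'$ partition $\{(\rho,r):0\le r<\rho\}$, and
\begin{equation}\label{eq:separation}
 d<\rho-r<4d\qquad\text{on }J\times J'.
\end{equation}
Each $J$ occurs in at most two pairs. We keep only the pairs for which $J'$ contains some $[k]$, so that $\inf J\ge\max\{3,2d\}$. Put $R=\sup J$ and $I=N^{-1}(J)$. Since $R\le\frac32\inf J$, equation \eqref{eq:front} gives
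\begin{equation}\label{eq:length}
 |I|\le1,\qquad C^{-1}|I|\le\frac d{\Lambda R\log R}\le C|I|.
\end{equation}
Let $Y^\pi$ and $h^\pi$ be the parts of $Y$ and $h$ with $[k]\in J'$. At each time $t$, the field $Y(t)$ is the sum of the $Y^\pi(t)$ over the pairs with $t\in I$.

Let $t\in I$ and $[k]\in J'$, and put $y=\log(N(t)/[k])>0$. Since $\log[k]\ge1$, we have $\log N(t)\le(1+y)\log[k]$, and so
\[
 t-t_k=\int_{[k]}^{N(t)}\frac{\mathrm d\rho}{\Lambda\rho\log\rho}
 \le\frac y{\Lambda\log[k]}\le\frac{y(1+y)}{\Lambda\log N(t)}.
\]
Moreover $y(1+y)e^{-y/4}\le C(1-e^{-y})\le Cd/N(t)$ by \eqref{eq:separation}. With \eqref{eq:length}, this gives $([k]/R)^{1/4}(t-t_k)\le C|I|$. Therefore
\begin{equation}\label{eq:age}
 \Bigl(\frac{[k]}R\Bigr)^{1/4}\Bigl(\frac{|\widehat Y(t,k)|}{|I|}+|\widehat h(t,k)|\Bigr)\le CH(t,k).
\end{equation}

\emph{Step 2: one square and one velocity block.}
For $K=1,2,4,\dots$, let $u_K$ be the part of $u$ with $K/2<|k|\le K$. Fix $\pi$ and $K$, and partition frequency space into cubes $q$ of side $K$. A further superscript $q$ denotes projection onto $q$. Put
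\[
 H_{\pi,q}^2=\sum_{k\in q,\ [k]\in J'}\int_IH(t,k)^2\dd t,
 \qquad H_\pi^2=\sum_qH_{\pi,q}^2.
\]
The number $H_\pi$ does not depend on $K$. For $s,t\in I$,
\[
 Y^{\pi,q}(t)=S(t-s)Y^{\pi,q}(s)+\int_s^tS(t-s')h^{\pi,q}(s')\dd s'.
\]
Apply Lemma~\ref{lem:strichartz} and Minkowski's inequality, and average over $s\in I$. Using \eqref{eq:age} and then \eqref{eq:length}, we obtain
\begin{align*}
 \norm{Y^{\pi,q}_B}_{L^2(I;L^\infty)}
 &\le C(KR\log R)^{1/2}\int_I\Bigl(\frac{\norm{W_RY^{\pi,q}}_2}{|I|}+\norm{W_Rh^{\pi,q}}_2\Bigr)\dd s\\
 &\le C(KR\log R)^{1/2}|I|^{1/2}H_{\pi,q}
 \le C\Bigl(\frac{Kd}\Lambda\Bigr)^{1/2}H_{\pi,q}.
\end{align*}
The spectrum of $u_K\times Y^{\pi,q}_B$ lies in the cube of side $3K$ concentric with $q$. These cubes have bounded overlap, so
\[
 \norm{u_K\times Y_B^\pi}_2\le C\norm{u_K}_2\Bigl(\sum_q\norm{Y_B^{\pi,q}}_\infty^2\Bigr)^{1/2}.
\]
Since $\norm{u_K}_2\le2K^{-1}\norm{\nabla u_K}_2$, it follows that
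\begin{equation}\label{eq:block}
 \int_I\norm{u_K\times Y_B^\pi}_2\dd t
 \le\frac C{\sqrt\Lambda}\Bigl(\frac dK\Bigr)^{1/2}\norm{\nabla u_K}_{L^2(I;L^2)}H_\pi.
\end{equation}

\emph{Step 3: summation.}
Let $t\in I$. By \eqref{eq:separation}, the spectrum of $Y^\pi(t)$ lies in $|k|<N(t)-d$. Hence neither the mean of $u$ nor a block $u_K$ with $K\le d$ contributes to $Q_{N(t)}(u\times Y_B^\pi)$. By \eqref{eq:block} and Cauchy--Schwarz, the left-hand side of \eqref{eq:leak} is at most
\[
 \frac C{\sqrt\Lambda}
 \Bigl(\sum_\pi\sum_{K>d}\Bigl(\frac dK\Bigr)^{1/2}\norm{\nabla u_K}_{L^2(I;L^2)}^2\Bigr)^{1/2}
 \Bigl(\sum_\pi\sum_{K>d}\Bigl(\frac dK\Bigr)^{1/2}H_\pi^2\Bigr)^{1/2}.
\]
For fixed $d$, each time belongs to $I$ for at most two pairs. Summing over dyadic $d<K$ therefore bounds the first double sum by $C\norm{\nabla u}_{L^2L^2}^2$. The second is at most $C\sum_\pi H_\pi^2$. Since the squares are disjoint, \eqref{eq:hardy} completes the proof.
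\end{proof}

\section{Stability of the field in the coupled system}\label{sec:stability}

\subsection{Galerkin solutions}

We truncate the velocity and keep Maxwell's equations exact. Let $\mathbb P$ be the Leray projection. Given $n\in\mathbb N$ and $g\in L^1(0,\infty;\cH)$, consider \eqref{eq:duhamel} and Ohm's law together with
\begin{equation}\label{eq:galerkin}
 \partial_tu-\nu\Delta u=P_n\mathbb PF,
 \qquad F=j\times B-u\cdot\nabla u,
 \qquad u(0)=P_nu_0.
\end{equation}
The nonlinear terms are Lipschitz on bounded subsets of $P_n\mathbb PL^2\times\cH$, so there is a unique local solution. Because $\ip{j\times B}u=-\ip j{u\times B}$, it satisfies \eqref{eq:energy} with equality. It is therefore global, and
\begin{equation}\label{eq:bound}
 \norm u_{L^\infty L^2}+\norm X_{L^\infty L^2}+\norm{\nabla u}_{L^2L^2}+\norm j_{L^2L^2}
 \le C_0(1+\norm g_{L^1L^2}),
\end{equation}
where $C_0$ depends only on $\nu,\sigma,u_0,X_0$. We call $(u,X)$ the \emph{Galerkin solution} of order $n$ with source $g$.

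\begin{lemma}[Low-frequency products]\label{lem:product}
For $K\ge1$ and scalar functions $a,b$,
\[
 \sum_{|k|\le K}[k]^{-2}|\widehat{ab}(k)|
 \le C\min\bigl\{K\norm a_2,\ K^{1/2}\norm a_3,\ \norm a_{H^1}\bigr\}\norm b_2.
\]
\end{lemma}

\begin{proof}
On $|k|\le K$, the sequence $[k]^{-2}$ has $\ell^1$ norm $O(K)$ and $\ell^{6/5}$ norm $O(K^{1/2})$. The first two bounds follow from the Hausdorff--Young inequality, applied to $ab$ in $L^1$ and in $L^{6/5}$.

For the third, it suffices to show that the matrix $[l+l']^{-2}[l]^{-1}$ is bounded on $\ell^2(\Z^3)$. This follows from Schur's test with the weight $[l]^{-3/2}$ and the convolution inequality
\[
 \sum_l[k+l]^{-2}[l]^{-\gamma}\le C_\gamma[k]^{1-\gamma},\qquad1<\gamma<3,
\]
used with $\gamma=5/2$ and $\gamma=3/2$.
\end{proof}

\subsection{Comparison with a regular field}

Equations involving $\cA$ are understood in the Duhamel sense.

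\begin{proposition}[Uniform stability of the field]\label{prop:stability}
Let $A\ge1$ and $0\le a<b\le A$. Let $(u,X)$ be a Galerkin solution with source $g$, for which the left-hand side of \eqref{eq:bound} is at most $A$. Suppose that $G\in C([a,b];\cH)$ satisfies $\sup_t\norm{G(t)}_{H^1}\le A$ and
\begin{equation}\label{eq:comparison}
 \partial_tG=\cA G-(j_G,0)+g-r,
 \qquad j_G=\sigma(G_E+u\times G_B),
\end{equation}
with $r\in L^1(a,b;\cH)$. Then
\begin{equation}\label{eq:stability}
 \sup_{[a,b]}\norm{X-G}_2+\int_a^b\norm{j-j_G}_2
 \le C\Bigl(\norm{X(a)-G(a)}_2+\int_a^b\norm r_2\Bigr).
\end{equation}
The constant depends only on $A,\nu,\sigma$, and not on the Galerkin order.
\end{proposition}

\begin{proof}
All constants below depend only on $A,\nu,\sigma$. Put
\[
 \widetilde X=X-G=(\widetilde E,\widetilde B),
 \qquad
 \tj=j-j_G=\sigma(\widetilde E+u\times\widetilde B),
\]
and
\[
 \beta=1+\norm u_{H^1}^2+\norm j_2^2+\norm\tj_2^2.
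\]
Sobolev embedding gives $\norm{j_G}_3\le C(1+\norm u_{H^1})$. Hence $\int_a^b\beta\le C$ and $\norm{j_G}_3\le C\beta^{1/2}$. Since $\partial_t\widetilde X=\cA\widetilde X-(\tj,0)+r$, on each interval $I=[t_0,t_1]\subset[a,b]$ we have
\begin{equation}\label{eq:unitary}
 \sup_I\norm{\widetilde X}_2\le\norm{\widetilde X(t_0)}_2+\int_I\norm r_2+Z,
 \qquad Z:=\int_I\norm\tj_2.
\end{equation}
We shall find $\eta=\eta(A,\nu,\sigma)>0$ such that
\begin{equation}\label{eq:claim}
 \int_I\beta\le\eta
 \quad\Longrightarrow\quad
 Z\le\norm{\widetilde X(t_0)}_2+\int_I\norm r_2.
\end{equation}
The interval $[a,b]$ splits into at most $1+C/\eta$ intervals of this kind, so iterating \eqref{eq:unitary} and \eqref{eq:claim} proves \eqref{eq:stability}.

Let $0<\eta\le\theta<1$, to be chosen later, and suppose that \eqref{eq:claim} fails on $I$. Then $|I|\le\eta$, $0<Z\le\eta$, and $\sup_I\norm{\widetilde X}_2\le2Z$. We split the velocity at a frequency determined by $Z$:
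\[
 K=\theta^2Z^{-2}\ge1,\qquad\lambda=\nu K^2,\qquad v=P_Ku,\qquad w=Q_Ku.
\]
Note that $Z\le K^{-1/2}$. We also use the decomposition
\begin{equation}\label{eq:force}
 F=\tj\times\widetilde B+j_G\times\widetilde B+j\times G_B-u\cdot\nabla u.
\end{equation}

\emph{Step 1: low frequencies.}
For $t\in I$ define
\[
 \alpha(t)=1+\sum_{|k|\le K}\Bigl(e^{-\nu|k|^2(t-t_0)/4}|\widehat u(t_0,k)|
 +\int_{t_0}^te^{-\nu|k|^2(t-s)/4}|\widehat F(s,k)|\dd s\Bigr).
\]
By Duhamel's formula for \eqref{eq:galerkin}, and by the form of the exponentials,
\begin{equation}\label{eq:majorant}
 1+\norm{v(t)}_\infty\le\alpha(t),
 \qquad
 \alpha(s)\le e^{\lambda(t-s)/4}\alpha(t)\quad(t_0\le s\le t).
\end{equation}
Apply the first bound of Lemma~\ref{lem:product} to the first term of \eqref{eq:force}, the second bound to the second term, and the third bound to the remaining two. This gives
\[
 \sum_{|k|\le K}[k]^{-2}|\widehat F(k)|
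 \le C\bigl(KZ\norm\tj_2+K^{1/2}Z\beta^{1/2}+\beta\bigr)
 \le C\bigl(KZ\norm\tj_2+\beta\bigr).
\]
The integral of the right-hand side over $I$ is at most $C(\theta^2+\eta)$. Each exponential in $\alpha$ has time integral at most $C\min\{|I|,[k]^{-2}\}$, and this sequence has $\ell^2$ norm $O(|I|^{1/4})$. Consequently,
\begin{equation}\label{eq:alpha}
 \int_I\alpha\le C(\theta^2+\eta^{1/4}).
\end{equation}

\emph{Step 2: high frequencies.}
Test \eqref{eq:galerkin} with $w$. Since $w\times\widetilde B=\sigma^{-1}\tj-\widetilde E-v\times\widetilde B$,
\[
 \ip{\tj\times\widetilde B}w
 =-\sigma^{-1}\norm\tj_2^2+\ip\tj{\widetilde E+v\times\widetilde B}
 \le-\frac1{2\sigma}\norm\tj_2^2+C\alpha^2Z^2.
\]
The spectrum of $w$ lies in $|k|>K$. Hence $\norm w_2\le K^{-1}\norm{\nabla w}_2$, $\norm w_6\le C\norm{\nabla w}_2$, and $\norm w_3\le CK^{-1/2}\norm{\nabla w}_2$. It follows that
\begin{align*}
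 |\ip{j_G\times\widetilde B+j\times G_B}w|
 &\le\norm{j_G}_3\norm{\widetilde B}_2\norm w_6+\norm j_2\norm{G_B}_6\norm w_3\\
 &\le\frac\nu2\norm{\nabla w}_2^2+\frac{C\beta}K.
\end{align*}
Since $v$ and $w$ are divergence-free,
\[
 |\ip{u\cdot\nabla u}w|
 =|\ip{v\cdot\nabla v}w-\ip{w\cdot\nabla w}v|\le\frac{2\alpha\beta}K.
\]
Altogether,
\begin{equation}\label{eq:high}
 \frac{\mathrm d}{\mathrm dt}\norm w_2^2+\lambda\norm w_2^2+\sigma^{-1}\norm\tj_2^2
 \le C\Bigl(\alpha^2Z^2+\frac{\alpha\beta}K\Bigr).
\end{equation}

\emph{Step 3: averaging over the viscous time.}
We control $\alpha$ only in $L^1$, so we must take a square root before integrating over $I$. Put $z=\norm\tj_2$ and
\[
 \mathsf Mf(t)=\lambda\int_{t_0}^te^{-\lambda(t-s)}f(s)\dd s,
 \qquad
 \beta^*(t)=\lambda\int_{t_0}^te^{-3\lambda(t-s)/4}\beta(s)\dd s.
\]
Then $\int_I\beta^*\le\frac43\eta$. By \eqref{eq:majorant}, $\mathsf M(\alpha^2)\le2\alpha^2$ and $\mathsf M(\alpha\beta)\le\alpha\beta^*$. Applying $\mathsf M$ to \eqref{eq:high} and using $\norm{w(t_0)}_2\le A$, we find
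\[
 (\mathsf Mz)^2\le\mathsf M(z^2)
 \le C\Bigl(\lambda e^{-\lambda(t-t_0)}+\alpha^2Z^2+\frac{\alpha\beta^*}K\Bigr).
\]
On the other hand, Fubini's theorem and Cauchy--Schwarz give
\[
 Z=\int_I\mathsf Mz+\int_Ie^{-\lambda(t_1-s)}z(s)\dd s\le\int_I\mathsf Mz+C\lambda^{-1/2}.
\]
Combine these two inequalities with \eqref{eq:alpha}. Since $K^{-1}\le\theta^{-2}\eta Z$ and $K^{-1/2}=\theta^{-1}Z$,
\begin{align*}
 Z&\le C\Bigl(\frac1K+Z\int_I\alpha+\Bigl(\frac\eta K\int_I\alpha\Bigr)^{1/2}\Bigr)\\
 &\le CZ\bigl(\theta^{-2}\eta+\theta^2+\eta^{1/4}+\theta^{-1}\eta^{1/2}\bigr).
\end{align*}
Choosing first $\theta$ and then $\eta$ small gives $Z\le Z/2$. This contradiction proves \eqref{eq:claim}.
\end{proof}

\section{Generic existence in the Leray class}\label{sec:generic}

From now on, $\cV$ denotes any one of the spaces in Theorem~\ref{thm:main}, including its high-frequency versions. We put $L=0$ when there is no restriction on the frequencies. Let $\cZ=L^1(0,\infty;\cV)$, with norm $\norm\cdot_{\cZ}$.

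\subsection{Relaxed solutions and their defect}

Consider the separable Fr\'echet space
\[
 \cY=L^2_{\rm loc}([0,\infty);L^3)\times C([0,\infty);H^{-1})\times C([0,\infty);\R),
\]
with locally uniform convergence in the last two factors. If $(u,X)$ is the Galerkin solution of order $n$ with source $g$, put $y_n[g]=(u,X,\norm X_2^2)\in\cY$.

Let $\cR\subset\cZ\times\cY$ be the set of all limits of sequences $(g_i,y_{n_i}[g_i])$ with $n_i\to\infty$. It is closed, by a diagonal argument. We call its elements $(g,u,X,e)$ \emph{relaxed solutions}, and we define their \emph{defect} on $[0,T]$ by
\[
 D_T=\int_0^T\bigl(e(t)-\norm{X(t)}_2^2\bigr)\dd t.
\]

\begin{lemma}[Compactness and closure]\label{lem:relaxed}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item Consider a sequence of Galerkin solutions or of relaxed solutions. If the sources are bounded in $\cZ$, the velocities are relatively compact in $L^2_{\rm loc}L^3$. If the sources are relatively compact in $\cZ$, the whole sequence is relatively compact in $\cZ\times\cY$.
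\item Every relaxed solution satisfies \eqref{eq:duhamel} and \eqref{eq:bound} with $j=\sigma(E+u\times B)$. Along a defining sequence, $j_i\rightharpoonup j$ in $L^2L^2$, and $X_i(t)\rightharpoonup X(t)$ in $\cH$ for every $t$.
\item The function $D_T$ is nonnegative and upper semicontinuous on $\cR$. If $D_T=0$ for every $T\in\mathbb N$, then $(u,X)$ is a global Leray solution with source $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For Galerkin solutions with bounded sources, \eqref{eq:bound} bounds $u$ in $L^2_{\rm loc}H^1$ and $F$ in $L^2L^1$. Thus $\partial_tu$ is bounded in $L^2_{\rm loc}H^{-2}$, and the Aubin--Lions lemma applies. Moreover,
\[
 \norm{\partial_tX}_{H^{-1}}+\Bigl|\frac{\mathrm d}{\mathrm dt}\norm X_2^2\Bigr|\le C(1+\norm j_2+\norm g_2).
\]
Relatively compact subsets of $L^1$ are uniformly integrable, so the second assertion of (a) follows from the Arzel\`a--Ascoli theorem. For a sequence of relaxed solutions, approximate the $i$th term within distance $1/i$ by a Galerkin solution.

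Along a defining sequence, the fields are bounded in $\cH$ and converge in $H^{-1}$, so they converge weakly at every time. The velocities converge strongly in $L^2_{\rm loc}L^2$. Hence $u_i\times B_i\to u\times B$ in distributions, and (b) follows from \eqref{eq:bound}.

The integral $\int_0^T\norm X_2^2$ is lower semicontinuous on $\cY$, which gives the first assertion of (c). If all the defects vanish, then $X_i\to X$ strongly in $L^2_{\rm loc}L^2$. Therefore $j_i\times B_i\to j\times B$ in distributions, and we can pass to the limit in \eqref{eq:galerkin}. By the bound on $\partial_tu_i$, the velocity has a weakly continuous representative with $u_i(t)\rightharpoonup u(t)$ for every $t$. Along a subsequence, $(u_i,X_i)(s)$ converges strongly in $L^2$ for $s=0$ and almost every $s>0$. The Galerkin energy identity then gives \eqref{eq:energy}.
\end{proof}

\subsection{A minimal causal family}

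A map between spaces of functions of time is \emph{causal} if, for every $t$, inputs that agree on $[0,t]$ have outputs that agree on $[0,t]$. No continuity or measurability is required. A closed set $\cK\subset\cR$ is \emph{admissible} if it contains the graph of a causal map $\Phi:\cZ\to\cY$. We write $\Pi$ for the projection of $\cZ\times\cY$ onto $\cZ$.

Fix a nonprincipal ultrafilter $\mathfrak U$ on $\mathbb N$. Every relatively compact sequence in a metric space has a limit along $\mathfrak U$, which is the limit of a subsequence. Agreement on $[0,t]$ is a closed condition. Hence a pointwise limit along $\mathfrak U$ of causal maps is causal.

\begin{lemma}[Minimal admissible set]\label{lem:minimal}
There is an admissible set $\cK$ with the following property. Let $\Psi_m:\cZ\to\cK$ be causal maps with $\Pi\Psi_m(g)\to g$ for every $g$. Let $\cO\subset\cK$ be such that, for every $g$, one has $\Psi_m(g)\in\cO$ for all large $m$. Then $\cO$ is dense in $\cK$.
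\end{lemma}

\begin{proof}
The maps $g\mapsto y_n[g]$ are causal, by uniqueness for the Galerkin system. Their limit along $\mathfrak U$ exists by Lemma~\ref{lem:relaxed}(a). Thus $\cR$ is admissible.

The fibers $\cR_g=\{y:(g,y)\in\cR\}$ are compact, and so is their product over $g\in\cZ$. The causal maps with graph in a given admissible set form a nonempty closed subset of this product. By compactness, the intersection of a chain of admissible sets is admissible. Zorn's lemma now provides a minimal admissible set $\cK$.

Given $\Psi_m$ and $\cO$, the limit of $\Psi_m(g)$ along $\mathfrak U$ exists by Lemma~\ref{lem:relaxed}(a). It has the form $(g,\Phi(g))$ with $\Phi$ causal, and it lies in $\overline\cO$. Hence $\overline\cO$ is admissible, and minimality gives $\overline\cO=\cK$.
\end{proof}

We fix this set $\cK$ and a causal map $\Phi$ whose graph it contains.

\begin{lemma}[Avoiding meager sets]\label{lem:avoid}
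If $\cG\subset\cZ$ is a dense $G_\delta$ set, then $\cK\cap\Pi^{-1}(\cG)$ is a dense $G_\delta$ subset of $\cK$.
\end{lemma}

\begin{proof}
Only density needs proof. Enumerate a countable dense subset of $\cV$. For $1\le i\le m^2$, define $q_m(g)$ on $[i/m,(i+1)/m)$ to be the first element of this list within distance $m^{-2}$ of the mean of $g$ over $[(i-1)/m,i/m)$. Put $q_m(g)=0$ at all other times.

The map $q_m$ is causal and has countable range. The delayed averaging operators are contractions of $\cZ$ which converge to the identity on continuous functions of compact support. The rounding error is at most $1/m$ in $\cZ$. Thus $q_m(g)\to g$ for every $g$.

By Baire's theorem, the intersection of the translates $\cG-f$, with $f$ in the range of $q_m$, is dense. Choose $h_m$ in it with $\norm{h_m}_{\cZ}\le1/m$. Then $h_m+q_m(g)\in\cG$ for every $g$, and Lemma~\ref{lem:minimal} applies to
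\[
 \Psi_m(g)=\bigl(h_m+q_m(g),\Phi(h_m+q_m(g))\bigr).\qedhere
\]
\end{proof}

Causality also allows the source to depend on the solution, although $\Phi$ may be discontinuous.

\begin{lemma}[Causal feedback]\label{lem:feedback}
Let $T>0$, and let $\Theta:\cZ\times L^2(0,T;L^3)\to\cZ$ be causal in its pair of arguments. Suppose that, for each $g$, the map $\Theta(g,\cdot)$ is continuous and has bounded range. Then there is a causal map $\Psi:\cZ\to\cK$ whose values $\Psi(g)=(g',u,X,e)$ satisfy
\[
 g'=\Theta(g,u|_{(0,T)}).
\]
\end{lemma}

\begin{proof}
For $l\in\mathbb N$, put $\delta=T/l$. Let $\mathsf d_lu$ be the function on $(0,T)$ equal to zero for $t\le\delta$ and to $u(t-\delta)$ for $t>\delta$. Starting from $u^0=0$, define $g^i=\Theta(g,\mathsf d_lu^i)$, and let $u^{i+1}$ be the velocity of $\Phi(g^i)$. By causality and induction, $u^{i+1}=u^i$ on $[0,i\delta]$. Hence $u^{l+1}=u^l$ on $[0,T]$.

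Write $g_{(l)}=g^l$ and $u_{(l)}=u^{l+1}$. The point $(g_{(l)},\Phi(g_{(l)}))\in\cK$ depends causally on $g$, has velocity $u_{(l)}$, and satisfies
\begin{equation}\label{eq:delay}
 g_{(l)}=\Theta(g,\mathsf d_lu_{(l)}).
\end{equation}
For fixed $g$, these sources are bounded. By Lemma~\ref{lem:relaxed}(a), the velocities are relatively compact, and so $\mathsf d_lu_{(l)}-u_{(l)}\to0$ in $L^2(0,T;L^3)$. By \eqref{eq:delay} and continuity, the sources are relatively compact. The same lemma then makes the whole sequence relatively compact. Its limit along $\mathfrak U$ defines $\Psi(g)$, and \eqref{eq:delay} passes to the limit.
\end{proof}

\subsection{Cancelling the leakage}

\begin{proposition}[Small defect at small cost]\label{prop:small}
For each $T\ge1$ there are causal maps $\Psi_m:\cZ\to\cK$ such that, for every $g\in\cZ$,
\[
 \Pi\Psi_m(g)\longrightarrow g,
 \qquad
 D_T(\Psi_m(g))\longrightarrow0
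 \qquad(m\to\infty).
\]
\end{proposition}

\begin{proof}
It suffices to consider integers $m\ge\max\{2,L\}$. Constants may depend on $T,\nu,\sigma$ and the initial data. Put $X_0^m=P_mX_0$ in case (i) of Theorem~\ref{thm:main}, and $X_0^m=(P_mE_0,B_0)$ in case (ii). In both cases $\xi_m=X_0-X_0^m$ satisfies
\[
 \xi_m\in\cV,\qquad\norm{\xi_m}_2\le\norm{X_0}_2,\qquad\norm{\xi_m}_2\to0,
\]
and $\norm{X_0^m}_{H^1}\le Cm$. Let $N(t)$ be the front \eqref{eq:front} with $N_0=m^3$ and $\Lambda=m$. Let $\tau\in(0,1/m]$; it will be chosen depending on $m$ but not on $g$.

\emph{Step 1: the feedback.}
Given $g\in\cZ$ and $u\in L^2(0,T;L^3)$, define $G=G^1+G^2$ on $[\tau,T]$ by
\begin{align*}
 G^1(t)&=S(t)X_0^m+\int_0^tS(t-s)P_mg(s)\dd s,\\
 G^2(t)&=-\int_\tau^tS(t-s)P_{N(s)}(j_G(s),0)\dd s,
 \qquad j_G=\sigma(G_E+u\times G_B).
\end{align*}
The first part satisfies
\begin{equation}\label{eq:G1}
 \sup_t\norm{G^1(t)}_{H^1}\le Cm(1+\norm g_{\cZ}).
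\end{equation}
The second formula is a linear ordinary differential equation for $G^2$ in the finite-dimensional space $P_{N(T)}\cH$. Since
\begin{equation}\label{eq:jG}
 \norm{j_G}_2\le C(1+\norm u_3)\norm G_{H^1},
\end{equation}
its coefficients are integrable in time. By Gronwall's lemma, $G\in C([\tau,T];H^1)$ depends continuously on $u$ and causally on $(g,u)$. Its norm is bounded in terms of $m$, $\norm g_{\cZ}$ and $\norm u_{L^2(0,T;L^3)}$, uniformly in $\tau$.

Let $\phi(t)=Q_{N(t)}j_G(t)$ on $[\tau,T]$, and $\phi=0$ at other times. Then
\begin{equation}\label{eq:Geq}
 \partial_tG=\cA G-(j_G,0)+P_mg+(\phi,0)\qquad\text{on }[\tau,T].
\end{equation}
Fix a continuous $\zeta:[0,\infty)\to[0,1]$ equal to one on $[0,1]$ and to zero on $[2,\infty)$. Define
\begin{equation}\label{eq:Theta}
 \Theta(g,u)(t)=P_mg(t)-\frac{\mathbf 1_{[0,\tau]}(t)}\tau\,\xi_m
 +\zeta\Bigl(\int_0^t\norm\phi_2\Bigr)(\phi(t),0).
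\end{equation}
The second term removes the rough part of the initial field. The third cancels the leakage, and the factor $\zeta$ keeps its norm in $\cZ$ at most two. All three terms take values in $\cV$. The map $\Theta$ is causal and continuous in $u$, and
\begin{equation}\label{eq:Theta-bound}
 \norm{\Theta(g,u)}_{\cZ}\le\norm g_{\cZ}+\norm{X_0}_2+2.
\end{equation}
Let $\Psi_m$ be the map given by Lemma~\ref{lem:feedback}.

\emph{Step 2: comparison and the choice of $\tau$.}
Assume that $\norm g_{\cZ}\le m$, and write $\Psi_m(g)=(g',u,X,e)$. Let $G$ and $\phi$ be those associated with $(g,u)$. Take Galerkin solutions $(u_i,X_i)$, with sources $g_i\to g'$, which define this relaxed solution. By \eqref{eq:Theta-bound}, the left-hand side of \eqref{eq:bound} is at most
\[
 M=C_0(4+\norm{X_0}_2+\norm g_{\cZ}),
\]
both for large $i$ and in the limit. This number does not depend on $m$ or $\tau$. Below, $C_m$ denotes constants that may depend on $m$, but not on $\tau$ or on $g$ with $\norm g_{\cZ}\le m$. In particular, $\sup_t\norm G_{H^1}\le C_m$.

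Let $T'\in(\tau,T]$ be the largest time such that $\int_0^{T'}\norm\phi_2\le1$. On $(\tau,T')$ we have $g'=P_mg+(\phi,0)$. Put $j_{G,i}=\sigma(G_E+u_i\times G_B)$, so that $j_{G,i}\to j_G$ in $L^2(\tau,T;L^2)$. By \eqref{eq:Geq}, the field $G$ satisfies \eqref{eq:comparison} on $[\tau,T']$ with velocity $u_i$, source $g_i$ and remainder
\[
 r_i=g_i-g'-(j_{G,i}-j_G,0)\longrightarrow0\quad\text{in }L^1(\tau,T';\cH).
\]
At time $\tau$, formulas \eqref{eq:duhamel} and \eqref{eq:Theta} give
\[
 X_i(\tau)-G(\tau)=S(\tau)\xi_m-\frac1\tau\int_0^\tau S(\tau-s)\xi_m\dd s
 -\int_0^\tau S(\tau-s)(j_i,0)\dd s+o(1)
\]
in $\cH$ as $i\to\infty$. Therefore
\[
 \limsup_i\norm{X_i(\tau)-G(\tau)}_2\le C_m\omega_m(\tau),
 \qquad
 \omega_m(\tau)=\sqrt\tau+\sup_{0\le s\le\tau}\norm{S(s)\xi_m-\xi_m}_2.
\]
For fixed $m$, we have $\omega_m(\tau)\to0$ as $\tau\to0$. Proposition~\ref{prop:stability} and weak lower semicontinuity yield
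\begin{equation}\label{eq:close}
 \limsup_i\sup_{[\tau,T']}\norm{X_i-G}_2+\norm{j-j_G}_{L^1(\tau,T';L^2)}\le C_m\omega_m(\tau).
\end{equation}

We next transfer the Joule bound from $j$ to $j_G$. In this paragraph, time norms are taken over $(\tau,T')$. Interpolation in \eqref{eq:bound} bounds $u$ in $L^4L^3$, so \eqref{eq:jG} gives $\norm{j_G}_{L^4L^2}\le C_m$. Interpolating \eqref{eq:close} with $\norm{j-j_G}_{L^2L^2}\le C_m$, we obtain
\[
 \norm{j_G}_{L^2L^2}^2
 \le\norm j_{L^2L^2}^2+2\norm{j_G}_{L^4L^2}\norm{j-j_G}_{L^{4/3}L^2}
 \le M^2+C_m\omega_m(\tau)^{1/2}.
\]
We now fix $\tau=\tau_m\le1/m$ so small that, whenever $\norm g_{\cZ}\le m$,
\begin{equation}\label{eq:choice}
 \limsup_i\sup_{[\tau,T']}\norm{X_i-G}_2\le\frac1m,
 \qquad
 \norm{j_G}_{L^2(\tau,T';L^2)}\le M+1.
\end{equation}

\emph{Step 3: the cost and the defect.}
Fix $g$, and let $m\ge\norm g_{\cZ}$. Since $Q_{N(t)}G^2(t)=0$,
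\[
 \sigma^{-1}\phi=Q_{N(t)}(G_E^1+u\times G_B^1)+Q_{N(t)}(u\times G_B^2).
\]
A product of two $H^1$ functions lies in $W^{1,3/2}\subset H^{1/2}$. By \eqref{eq:G1}, the $L^2$ norm of the first term is therefore at most
\[
 CN_0^{-1/2}(1+\norm u_{H^1})\norm{G^1}_{H^1}
 \le Cm^{-1/2}(1+\norm u_{H^1})(1+\norm g_{\cZ}).
\]
For the second term, apply Theorem~\ref{thm:front} with $h=-\mathbf 1_{[\tau,T']}(j_G,0)$ and use \eqref{eq:choice}. Together these give
\[
 \int_0^{T'}\norm\phi_2\le C_g\,m^{-1/2},
\]
where $C_g$ does not depend on $m$. For large $m$ the right-hand side is less than one, which forces $T'=T$. It follows that
\[
 \norm{g'-g}_{\cZ}\le\norm{Q_mg}_{\cZ}+\norm{\xi_m}_2+C_g\,m^{-1/2}\longrightarrow0.
\]
Finally, for $t\in[\tau,T]$, weak convergence of $X_i(t)$ and \eqref{eq:choice} give
\[
 e(t)-\norm{X(t)}_2^2=\lim_i\norm{X_i(t)-G(t)}_2^2-\norm{X(t)-G(t)}_2^2\le m^{-2}.
\]
On $[0,\tau]$ we use $e\le M^2$. Thus $D_T(\Psi_m(g))\le M^2/m+T/m^2\to0$.
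\end{proof}

\subsection{The category argument}

We use the Lusin--Sierpi\'nski theorem \cite[Theorem~21.6]{Kechris}: every analytic subset of a Polish space has the Baire property, that is, it differs from an open set by a meager set. In particular, this applies to the image of a Borel set under a continuous map between Polish spaces.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\cK$ is closed in $\cZ\times\cY$, so it is a Polish space. For positive integers $T$ and $l$, the set $\cK\cap\{D_T<1/l\}$ is open in $\cK$ by Lemma~\ref{lem:relaxed}(c). It is dense by Proposition~\ref{prop:small} and Lemma~\ref{lem:minimal}. Hence
\[
 \cK_0=\cK\cap\{D_T=0\text{ for every }T\in\mathbb N\}
\]
is a dense $G_\delta$ subset of $\cK$. By Lemma~\ref{lem:relaxed}(c), every source in $\Pi(\cK_0)$ admits a global Leray solution.

The set $\Pi(\cK_0)$ has the Baire property. If it were not residual, there would be a nonempty open set $U\subset\cZ$ and a dense $G_\delta$ set $\cG\subset\cZ$ with
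\[
 \Pi(\cK_0)\cap\cG\cap U=\emptyset.
\]
By Lemma~\ref{lem:avoid} and Baire's theorem, $\cK_0\cap\Pi^{-1}(\cG)$ is dense in $\cK$. The set $\cK\cap\Pi^{-1}(U)$ is open in $\cK$, and it is nonempty because $\cK$ contains the graph of $\Phi$. These two sets must meet, which is a contradiction.
\end{proof}

\begin{remark}[Scope of the result]
Theorem~\ref{thm:main} provides Leray solutions with sources tending to zero in $L^1(0,\infty;\cH)$. It gives no modulus of compactness for their fields, because the front moves off to infinity as the source becomes small. The limit is an unforced relaxed solution, and we do not know whether its defect vanishes. The hypothesis $B_0\in H^1$ in case (ii) is used only in the choice of $X_0^m$: an electric impulse removes the rough part of $E_0$, but not that of $B_0$.
\end{remark}

\end{document}
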